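\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\PP}{{\mathcal P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Inj}{Inj}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\begin{document}

\title[Besicovitch's theorem in fractional dimension]{A regular $s$-set with no Lipschitz tangent has $\HH^s$-null projections: Besicovitch's theorem in fractional dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Buffon needle problem quantifies Besicovitch's theorem that an unrectifiable set of finite length has null projections. Below the critical dimension, the analogue of that theorem has been known for self-similar sets. We prove it without self-similarity: if an Ahlfors $s$-regular set in $\R^d$, $s\le m$, has no weak tangent lying in an $m$-dimensional Lipschitz graph, then almost all its projections to $m$-planes have zero $\HH^s$ measure and full Assouad dimension. We also prove a power law as $s\to1$: a uniformly non-flat $s$-regular planar set projects injectively only in a set of directions of measure at most $C(1-s)^c$. In particular, such sets span a positive measure of directions in a range of dimensions below Marstrand's threshold $1$.
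\end{abstract}

\section{Definitions and results}

Let $1\le m<d$, and let $\pi_V$ be the orthogonal projection of $\R^d$ onto $V\in G(d,m)$. The Grassmannian carries the metric $\|\pi_V-\pi_{V'}\|$ and its invariant measure. In $\C$ we write $\pi_\theta z=\operatorname{Re}(ze^{-i\theta})$, $\theta\in[0,\pi)$. Balls are closed.

A closed set $E$ with more than one point is \textbf{$(s,A)$-regular} if it is the support of a measure $\mu$ with
$$A^{-1}r^s\le\mu(B(x,r))\le Ar^s,\qquad x\in E,\ 0<r\le\diam E.$$
Such a $\mu$ is comparable to $\HH^s|_E$. A \textbf{weak tangent} of a closed set $E$ is a local Hausdorff limit of sets $(E-x_j)/r_j$, where $x_j\in E$ and $r_j\to0$. A set $F$ is a \textbf{graph over $V$} if $|\pi_V(x-y)|\ge c|x-y|$ on $F$ for some $c>0$. Equivalently, $F$ lies in the graph of a Lipschitz map $V\to V^\perp$.

\begin{theorem}\label{main}
Let $0<s\le m$ and let $E\subset\R^d$ be compact and $s$-regular. Suppose that no weak tangent of $E$ is a graph over an $m$-plane. Then for almost every $V\in G(d,m)$,
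$$\HH^s(\pi_VE)=0\qquad\text{and}\qquad\dim_{\rm Assouad}\pi_VE=m.$$
\end{theorem}

A weak tangent that is a graph over $V$ has projections of positive $\HH^s$ measure onto all planes near $V$. The proof of the theorem applies to the weak tangents of $E$ too. So the hypothesis is necessary and sufficient for $E$ and all its weak tangents to have null projections almost everywhere.

A gasket with contraction ratio below $1/3$ is a graph over some lines. The second result says that such lines become rare as the dimension approaches $1$. Call $E\subset\C$ \textbf{$\eta$-non-flat}, $0<\eta\le1$, if for every $x\in E$, $0<r\le\diam E$ and every line $\ell$, some point of $E\cap B(x,r)$ is at distance at least $\eta r$ from $\ell$. Let $\Inj(E)$ be the set of $\theta$ for which $\pi_\theta$ is injective on $E$. For a subset $W$ of a product we write $W_x$ and $W^\theta$ (or $W^V$) for its sections.

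\begin{theorem}\label{power}
Let $E\subset\C$ be $(s,A)$-regular and $\eta$-non-flat, $0<s\le1$. There are $C,c>0$, depending only on $A$ and $\eta$, such that
\begin{equation}\label{inj}
|\Inj(E)|\le C(1-s)^c.
\end{equation}
If $E$ is compact, there is a Borel set $W\subset E\times[0,\pi)$ such that $\HH^s(\pi_\theta(E\setminus W^\theta))=0$ for every $\theta$, and
$$\int_0^\pi\HH^s(W^\theta)\,d\theta\le C(1-s)^c\,\HH^s(E).$$
\end{theorem}

Let $\G(r)$ be the attractor of the maps $z\mapsto rz+e^{2\pi ij/3}$, $j=0,1,2$, and let $s=\log3/\log(1/r)$.

\begin{corollary}\label{gasket}
For $1/4\le r\le1/3$,
$$c(1-3r)\le|\{\theta:\HH^s(\pi_\theta\G(r))>0\}|\le C(1-3r)^c.$$
\end{corollary}

For $s=m$, the first conclusion of Theorem \ref{main} is a case of the Besicovitch--Federer theorem. At that dimension the work has gone into rates. Power laws for the Favard length were proved in \cite{NPV} for the four-corner set and in \cite{BV} for the gasket. The sharp exponent for the four-corner set is in \cite{MU}, and general regular sets are treated in \cite{O}, \cite{D}.

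For $s<m$ projections typically keep their dimension, and the question is about $\HH^s$ measure. It goes back to Marstrand \cite{Mar} and to Mart\'\i n and Mattila \cite{MM}. The closest earlier result is due to Peres, Simon and Solomyak \cite{PSS}: a separated planar self-similar set without rotations has an $\HH^s$-null projection in almost every direction in which it does not project injectively. Self-similar sets with dense rotations are treated in \cite{E}, \cite{Fa}, and the Assouad dimension of projections of self-similar sets in \cite{FO}. As for \eqref{inj}, Marstrand's slicing theorem gives $|\Inj(E)|=0$ when $\dim E>1$. We know of no earlier result giving $|\Inj(E)|<\pi$ for general non-flat regular sets of dimension below $1$.

\section{General philosophy}

As in \cite{NPV}, \cite{BV}, a projection is small because pieces of the set line up in tall stacks. At the critical dimension the stacks are fed by a divergent energy integral. For $s<m$ the average height of a stack is bounded, and tall ones have to be built one point at a time.

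A \textbf{pattern} is a list $p=(p_1,\dots,p_k)$ of points of $\Z^d$, repetitions allowed, with $p_1=0$. A \textbf{$p$-stack of $F$ over $V$} consists of points $x_1,\dots,x_k\in F$ and a radius $\rho>0$ with
\begin{equation}\label{stack}
|x_i-x_j|>2\rho\quad(i\ne j),\qquad|\pi_V(x_i-x_1-\rho p_i)|<\rho\quad(1\le i\le k).
\end{equation}

\begin{theorem}\label{stacks}
Every nonempty closed $F\subset\R^d$ has a weak tangent $F'$ with the following property. For almost every $V$, either $F'$ is a graph over $V$, or $F$ has stacks of all patterns over $V$.
\end{theorem}

The patterns $(0,\dots,0)$ control Hausdorff measure. We use tangent measures in the sense of Preiss, see \cite[Chapter 14]{Mat}.

\begin{theorem}\label{structure}
Let $E\subset\R^d$ be a Borel set with $\HH^s(E)<\infty$ and with positive lower $s$-density $\HH^s$-almost everywhere on $E$. There is a Borel set $W\subset E\times G(d,m)$ such that:
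\begin{enumerate}
\item[(a)] $\HH^s(\pi_V(E\setminus W^V))=0$ for every $V$;
\item[(b)] for $\HH^s$-almost every $x\in E$ and every tangent measure $\nu$ of $\HH^s|_E$ at $x$, the set $\spt\nu$ has a weak tangent which is a graph over almost every $V\in W_x$.
\end{enumerate}
\end{theorem}

These two theorems give Theorem \ref{main}. For regular $E$, the supports of tangent measures are weak tangents of $E$, and so are their own weak tangents. Hence $W_x$ is null for almost every $x$. By Fubini, $\HH^s(W^V)=0$ for almost every $V$, and then (a) gives $\HH^s(\pi_VE)=0$. Next apply Theorem \ref{stacks} to $E$, with the pattern that lists $\Z^d\cap B(0,R)$. The projected stack lies in a ball of $V$ of radius $(R+1)\rho$ and is $C\rho$-dense there. Since $R$ is arbitrary, the Assouad dimension is $m$.

Weak tangents of an $(s,A)$-regular $\eta$-non-flat set have the same two properties. So the second part of Theorem \ref{power} follows from Theorem \ref{structure} and \eqref{inj}.

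Now consider Corollary \ref{gasket}. The sets $\G(r)$ are regular and non-flat with uniform constants, and $1-s\asymp1-3r$. Every weak tangent $F'$ contains a homothetic copy of $\G(r)$, so $\Inj(F')\subset\Inj(\G(r))$. By Theorem \ref{structure}, the projection is null for almost every $\theta\notin\Inj(\G(r))$, as in \cite{PSS}. So \eqref{inj} gives the upper bound. For $\theta$ near $\pi/2$, the projected digits are affinely equivalent to $0,1+u,2$ with $|u|\le C|\theta-\pi/2|$. The three first-level pieces have disjoint hulls if $2r/(1-r)<1-|u|$. Then the projection has positive $\HH^s$ measure, which gives the lower bound.

It remains to explain \eqref{inj}. Injectivity is a statement at infinite resolution, and the main step converts it to a bound at every finite resolution. In the next theorem and in Sections \ref{sums}--\ref{isolate}, the set $E\subset\C$ is $(s,A)$-regular and $\eta$-non-flat, with measure $\mu$. We assume $1/2\le s\le1$ and $\diam E\ge1$. Constants depend only on $A$ and $\eta$ unless stated otherwise, and $\mu_Q:=\mu|_Q$.

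\begin{theorem}\label{overlap}
There are $t<1$ and $0<\kappa\le1$ such that the following holds for $s\in[t,1]$. Let $\mu_1$ be the restriction of $\mu$ to $[-2,2)^2$. For $0<w\le1$ and $T\ge0$,
$$\int_{\Inj(E)}(\mu_1\times\mu_1)\{|z-z'|\ge Tw,\ |\pi_\theta(z-z')|\le w\}\,d\theta\le Cw^s(1+T)^{-\kappa}.$$
\end{theorem}

Over $n=1/(1-s)$ dyadic scales, $w^s$ is comparable to $w$. So in an injective direction the projected measure has bounded $L^2$ norm for $n$ generations, and at some scale it is nearly uniform. Two nearby directions with this property would force $E$ to be flat. Injective directions therefore occur in short, well separated clusters, and \eqref{inj} follows.

\section{Locating the stacks}

\begin{proof}[Proof of Theorem \ref{stacks}]
The small rotation used below comes from \cite{PSS}. We replace self-similarity by a minimal family of tangents, in the spirit of Furstenberg's galleries \cite{Fu}.

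The closed sets containing $0$ form a compact metrizable space under local Hausdorff convergence. Call a family of them invariant if, with each member $H$, it contains $(H-x)/r$ for all $x\in H$ and $r>0$. The weak tangents of $F$ form a nonempty closed invariant family. By Zorn's lemma it contains a minimal such family $\M$. Let $F'$ be any member of $\M$.

Let $N$ be the set of $V$ such that $\pi_V$ fails to be injective on some member of $\M$. If $V\notin N$, then $F'$ is a graph over $V$. Otherwise we could take $x_j\ne y_j$ in $F'$ with $|\pi_V(x_j-y_j)|/|x_j-y_j|\to0$, and a limit of the sets $(F'-x_j)/|x_j-y_j|$ would show that $V\in N$.

Let $U_p$ be the set of $V$ over which some member of $\M$ has a $p$-stack. The conditions \eqref{stack} are open and survive translation and dilation. Hence $U_p$ is open, and $F$ itself has a $p$-stack over each $V\in U_p$. Fix $V_0\in U_p$. The members of $\M$ with no $p$-stack over $V_0$ form a closed invariant proper subfamily, so there are none. By compactness there is $K=K(V_0,p)$ with this property:
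\begin{quote}
every member of $\M$ contains points $x_1,\dots,x_k\in B(0,K)$ which, with some $\rho\in[K^{-1},K]$, form a $p$-stack over all $V\in B(V_0,K^{-1})$.
\end{quote}

Let $p'=(p_1,\dots,p_k,q)$, and suppose that $V_0\in N\cap U_p$. Choose $H\in\M$ and a unit vector $y\in H$ with $\pi_{V_0}y=0$. For small $r$, apply the property above to $H/r$. We obtain $x_1,\dots,x_k\in H\cap B(0,Kr)$ and $\rho\in[r/K,Kr]$ forming a $p$-stack over all $V\in B(V_0,K^{-1})$.

The vector $v=y-x_1-\rho q$ is within $O(r)$ of $y$. So there is a plane $V_1\perp v$ within $O(r)$ of $V_0$. If $V\in B(V_1,r/2K)$, then $|\pi_Vv|<r/K\le\rho$. Also $|y-x_i|>2\rho$. Thus $x_1,\dots,x_k,y$ is a $p'$-stack over all these $V$.

So for every small $r$, the set $U_{p'}$ contains a ball of radius $r/2K$ within distance $O(r)$ of $V_0$. Hence $V_0$ is not a density point of the complement of $U_{p'}$, and $(N\cap U_p)\setminus U_{p'}$ is null. There are countably many patterns, and $U_{(0)}=G(d,m)$. By induction, almost every $V\in N$ lies in all the sets $U_p$.
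\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $\mu=\HH^s|_E$ and $W=\bigcup_nW(n)$, where
$$W(n)=\{(x,V):\ x\in E,\ \pi_V\mu(B(\pi_Vx,\rho))\le n\rho^s\text{ for all }0<\rho<1/n\}.$$
The finite measure $\pi_V\mu$ has infinite upper $s$-density at every point of $\pi_V(E\setminus W^V)$. This gives (a), by \cite[Theorem 6.9]{Mat}.

By the density theorem and Fubini, almost every $x$ has the following property: for almost every $V\in W_x$ there is $n$ such that $x$ is a $\mu$-density point of $W(n)^V$. By \cite[Lemma 14.7]{Mat}, at almost every $x$ tangent measures exist and all of them are $s$-regular. Fix such an $x$, with positive lower and finite upper density. Let $\nu$ be the limit of the blow-ups of $\mu$ at $x$ with radii $r_j$. The normalizing factors are then comparable to $r_j^{-s}$.

Fix $V$ and $n$ as above. Suppose that $x_1,\dots,x_k$ and $\rho$ form a $(0,\dots,0)$-stack of $\spt\nu$ over $V$. For large $j$, the disjoint balls $B(x+r_jx_i,r_j\rho)$ each have $\mu$-measure at least $c(r_j\rho)^s$, where $c$ does not depend on the stack. Since $x$ is a density point, the first ball contains a point $z\in W(n)^V$. All $k$ balls project into $B(\pi_Vz,3r_j\rho)$. Hence $ck\le3^sn$.

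So $\spt\nu$ does not have stacks of all patterns over $V$, and Theorem \ref{stacks} gives (b).
\end{proof}

\section{Sums and heavy tubes}\label{sums}

We need two estimates with power savings that stay uniform as $s\to1$. Both start from a standard fact about porosity.

\begin{lemma}\label{porous}
Let $(Y,\nu)$ be a metric measure space and $0<u\le2$. Suppose that balls of radius $r$ have measure at most $Kr^u$, and at least $K^{-1}r^u$ if $r\le1$. Let $f\ge0$ be $2$-Lipschitz. Suppose that every ball of radius $r\le1$ contains a point where $f\ge br$, with $0<b\le1$. Then
$$\nu(B(p,a)\cap\{f\le r\})\le Ca^u(r/a)^\gamma,\qquad0<r\le a\le1,$$
with $C,\gamma>0$ depending only on $K$ and $b$.
\end{lemma}

\begin{proof}
Put $r_k=a(b/100)^k$ and $Z_k=B(p,a+r_k)\cap\{f\le r_k\}$. Take a maximal $r_k/5$-separated subset of $Z_{k+1}$. Within $r_k/20$ of each of its points there is a point where $f\ge br_k/20$. The balls of radius $br_k/80$ about the new points are disjoint and lie in $Z_k\setminus Z_{k+1}$. Hence $\nu(Z_{k+1})\le C\nu(Z_k\setminus Z_{k+1})$, and $\nu(Z_k)$ decays geometrically.
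\end{proof}

Write $\ell(r)$ for the $r$-neighborhood of a line $\ell$. Taking $f=\dist(\cdot,\ell)$ on $E$ gives
\begin{equation}\label{line}
\mu(B(x,1)\cap\ell(r))\le Cr^\gamma.
\end{equation}

The next lemma is a variant of the additive energy bounds of \cite{DZ}, \cite{CT}. Non-flatness takes the place of their assumption that the dimension is not an integer. We decrease $\gamma$ as needed, so that $\gamma\le1$.

\begin{lemma}\label{energy}
For every square $P$ of side $a\le1$ and every $r>0$,
$$\mu_P^4\{|z_1+z_2-z_3-z_4|\le r\}\le Ca^{4s}(r/a)^{s+\gamma}.$$
\end{lemma}

\begin{proof}
We claim that there is $b>0$ with the following property. For all $x,y\in E$, $v\in\C$ and $r\le1$, there are $x'\in E\cap B(x,r)$ and $y'\in E\cap B(y,r)$ with $\dist(x'+y',v+E)\ge br$.

Suppose not. Along a sequence of counterexamples, pass to limits $F_1,F_2,F_3$ of $(E-x)/r$, $(E-y)/r$ and $(v+E-x-y)/r$. These sets contain $0$. At scales below $1$ they are non-flat and regular, with a common dimension $s\le1$. If $U$ is the open unit disc, then
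$$(F_1\cap U)+(F_2\cap U)\subset F_3.$$
In particular $F_1\cap U$ is a subset of $F_3$ of positive measure. Let $x_0$ be one of its density points in $F_3$. Then every point of $F_3\cap B(x_0,R)$ is within $o(R)$ of $F_1$ as $R\to0$.

Fix $n$ and let $\rho\to0$. Choose $h_1,h_2\in F_2\cap B(0,\rho)$ with $|h_1|\ge\eta\rho$ and $\dist(h_2,\R h_1)\ge\eta\rho$. Adding $h_1$ or $h_2$ to a point of $F_1\cap B(x_0,3n\rho)$ gives a point of $F_3$, hence a point within $o(\rho)$ of $F_1$. By induction, all the points $x_0+ih_1+jh_2$, $0\le i,j\le n$, are within $o(\rho)$ of $F_1$. So $F_1\cap B(x_0,3n\rho)$ contains $n^2$ points that are $\eta\rho/2$-separated. Regularity allows at most $Cn$ such points. For large $n$ this is a contradiction, and the claim follows.

Apply Lemma \ref{porous} to $E\times E$ with the maximum metric and $f(x,y)=\dist(x+y,v+E)$. For $r\le a$ we get
$$(\mu_P\times\mu_P)\{\dist(z_1+z_2,z_3+E)\le r\}\le Ca^{2s}(r/a)^\gamma$$
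for every $z_3$. Integration in $z_4$ contributes $Cr^s$, and integration in $z_3$ contributes $Ca^s$. The case $r>a$ is trivial.
\end{proof}

The second estimate uses the Furstenberg set theorem of Ren and Wang. A finite $\delta$-separated set $S$ of points or lines is a \textbf{$(\delta,u,K)$-set} if each ball of radius $\rho\ge\delta$ contains at most $K\rho^u|S|$ of its elements. The following is \cite[Theorem 4.1]{RW}, stated there for dyadic squares and tubes.

\begin{theorem}\label{RW}
Given $0<\sigma\le t\le1$ and $\epsilon>0$, there is $\beta>0$ such that the following holds for small $\delta$. Let $\PP$ be a nonempty $(\delta,t,\delta^{-\beta})$-set of points in a fixed disc, and let $\LL$ be a $\delta$-separated set of lines. Suppose that for each $z\in\PP$ there is a $(\delta,\sigma,\delta^{-\beta})$-set $\LL(z)\subset\LL$ of between $M$ and $2M$ lines passing within $O(\delta)$ of $z$. Then $|\LL|\ge\delta^{\epsilon-(\sigma+t)/2}M$.
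\end{theorem}

Let $Q,Q'$ be dyadic unit squares with $1\le\dist(Q,Q')\le10$. Let $Q_*,Q'_*$ be their $1/4$-neighborhoods, and let $\ell_{zz'}$ be the line through $z$ and $z'$. A pair $(z,z')\in(E\cap Q)\times(E\cap Q')$ is \textbf{$(\sigma,\delta)$-heavy} if
$$\mu\big(\ell_{zz'}(\delta)\cap(Q_*\cup Q'_*)\big)>\delta^\sigma.$$
The next proof follows the bootstrapping for thin tubes in \cite{OSW}. We need the power bound on the exceptional pairs.

\begin{lemma}\label{heavy}
Let $1/2\le t<1$ and $0<\sigma<t$. There are $C,c>0$, depending on $\sigma,t,A,\eta$, such that for $s\in[t,1]$ and $\delta\le1$ the $(\sigma,\delta)$-heavy pairs have $\mu\times\mu$ measure at most $C\delta^c$.
\end{lemma}

\begin{proof}
For $\sigma<\gamma$ this follows from \eqref{line}. It suffices to show that the statement for $\sigma$, with exponent $c_1$, implies the statement for any $\sigma'<(\sigma+t)/2$. Put $3\epsilon=(\sigma+t)/2-\sigma'$ and take $\beta$ from Theorem \ref{RW}. Let $\tau=\min(c_1\beta,\beta,\epsilon)/20$.

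By symmetry it is enough to reach a contradiction, for small $\delta$, if the pairs with $\mu(\ell_{zz'}(\delta)\cap Q_*)>\delta^{\sigma'}/2$ have measure at least $\delta^\tau$. Discard the pairs that are $(\sigma,\rho)$-heavy for some dyadic $\rho\le\delta^{\beta/10}$. They have measure at most $C\delta^{c_1\beta/10}\le\delta^\tau/2$. The remaining pairs satisfy
\begin{equation}\label{noncon}
\mu(\ell_{zz'}(\rho)\cap Q'_*)\le C\delta^{-\beta/10}\rho^\sigma\qquad\text{for all }\rho>0.
\end{equation}

Fix a maximal $\delta$-separated family of lines. Assign to each pair a line $\ell$ of this family within $\delta$ of $\ell_{zz'}$. Let $T_\ell=\ell(C\delta)$, so that $T_\ell$ contains $\ell_{zz'}(\delta)\cap(Q_*\cup Q'_*)$. Then $c\delta\le\mu(T_\ell\cap Q'_*)\le C$. By pigeonholing, there are $\lambda$ and a set $H$ of remaining pairs, of measure at least $\delta^{2\tau}$, whose lines satisfy $\lambda\le\mu(T_\ell\cap Q'_*)\le2\lambda$. Let $\LL$ be the set of these lines. A point of $Q_*\times Q'_*$ lies in boundedly many sets $T_\ell\times T_\ell$. Therefore
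\begin{equation}\label{few}
|\LL|\le C\delta^{-\sigma'}\lambda^{-1}.
\end{equation}

The points $z$ with $\mu(H_z)\ge c\delta^{2\tau}$ have measure at least $c\delta^{2\tau}$. For such $z$, let $\LL(z)$ consist of the lines assigned to the pairs $(z,z')\in H$. Then $|\LL(z)|\ge c\delta^{2\tau}/\lambda$. The tubes of $\LL(z)$ have bounded overlap in $Q'_*$. So by \eqref{noncon}, a ball of radius $\rho\ge\delta$ contains at most $C\delta^{-\beta/10}\rho^\sigma/\lambda$ lines of $\LL(z)$. Hence $\LL(z)$ is a $(\delta,\sigma,\delta^{-\beta})$-set.

Pigeonholing again, we find a $\delta$-separated set $\PP$ of at least $\delta^{3\tau-s}$ such points on which $|\LL(z)|$ is constant up to a factor $2$. By regularity and $s\ge t$, it is a $(\delta,t,\delta^{-\beta})$-set. Theorem \ref{RW} gives $|\LL|\ge c\delta^{\epsilon+2\tau-(\sigma+t)/2}\lambda^{-1}$. This contradicts \eqref{few}.
\end{proof}

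\section{Smoothness of the overlaps}

We prove Theorem \ref{overlap}. Fix a smooth even $\phi\ge0$ with integral $1$, supported in $[-1,1]$ and positive on $[-1/2,1/2]$. Put $\phi_w(u)=w^{-1}\phi(u/w)$ and $\psi_w=\phi_w-\phi_{w/2}$. Set
$$\sigma=1-\gamma/16,\qquad t=1-\gamma/32,$$
and assume that $s\in[t,1]$. For $Q,Q'$ as above, define
$$X_w(\theta)=\iint\phi_w(\pi_\theta(z'-z))\,d\mu_Q(z)\,d\mu_{Q'}(z').$$

\begin{lemma}\label{smooth}
There is $0<\kappa\le1$ such that $\|X_w-X_{w/2}\|_{L^1[0,\pi)}\le Cw^\kappa$ for $0<w\le1$.
\end{lemma}

\begin{proof}
We may assume that $w$ is small. We linearize at an intermediate scale, as is usual for nonlinear projections (compare \cite{KS}). Choose a dyadic $a\asymp w^{2/3}$. Let $P\subset Q$ and $P'\subset Q'$ range over the dyadic squares of side $a$ that meet $E$. There are at most $Ca^{-s}$ of them. Put
$$F_{PP'}(\theta,u)=\iint\psi_w(\pi_\theta(z'-z)-u)\,d\mu_P(z)\,d\mu_{P'}(z'),$$
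so that $X_w-X_{w/2}=\sum F_{PP'}(\cdot,0)$. Since $|z-z'|\ge1$, we always have
\begin{equation}\label{triv}
\int_0^\pi|F_{PP'}(\theta,0)|\,d\theta\le C\mu(P)\mu(P').
\end{equation}

\emph{Trading a rotation for a translation.} Let $v_0$ be the vector from the center of $P$ to that of $P'$. Choose $\theta_0$ with $\pi_{\theta_0}v_0=0$ and $\pi_{\theta_0+\pi/2}v_0=|v_0|$. Modulo $\pi$, the function $F_{PP'}(\cdot,0)$ is supported within $Ca$ of $\theta_0$. Let $J_{PP'}$ be the interval of length $C_0a$ centered at $\theta_0$, with $C_0$ large. For $\theta\in J_{PP'}$, $|u|\le a$ and $v\in P'-P$, Taylor's formula gives
$$\pi_{\theta-u/|v_0|}\,v=\pi_\theta v-u+O(a^2).$$
Replacing the left side by $\pi_\theta v-u$ changes the value of $\psi_w$ by at most $Ca^2w^{-2}$, and only where $|\pi_\theta v-u|\le Cw$. Averaging over $|u|\le a$, we obtain
\begin{equation}\label{trade}
\int_0^\pi|F_{PP'}(\theta,0)|\,d\theta\le\frac1{2a}\int_{J_{PP'}}\int_{-a}^a|F_{PP'}(\theta,u)|\,du\,d\theta+C\frac{a^2}w\mu(P)\mu(P').
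\end{equation}
The last terms add up to at most $Cw^{1/3}$.

\emph{The Fourier side.} Put
$$I_P(\theta)=\int_\R|\widehat{\psi_w}(\xi)|^2\,|\widehat{\mu_P}(\xi e^{i\theta})|^4\,d\xi.$$
By Cauchy--Schwarz and Plancherel,
\begin{equation}\label{CS}
\int_{-a}^a|F_{PP'}(\theta,u)|\,du\le Ca^{1/2}(I_PI_{P'})^{1/4}\le Ca^{1/2}\big(I_P^{1/2}+I_{P'}^{1/2}\big).
\end{equation}
Test Lemma \ref{energy} against a bump supported in $B(0,r)$ with nonnegative Fourier transform. This gives
$$\int_{|\xi|\le1/r}|\widehat{\mu_P}|^4\le Cr^{-2}a^{4s}(r/a)^{s+\gamma},\qquad r>0.$$
Also $|\widehat{\psi_w}(\xi)|\le C\min(w|\xi|,(w|\xi|)^{-1})$. Passing to polar coordinates and summing over dyadic $r$, we get
\begin{equation}\label{IP}
\int_0^\pi I_P(\theta)\,d\theta\le Ca^{4s-1}(w/a)^{s+\gamma-1}.
\end{equation}

\emph{Summing over pairs.} Let $C_1$ be large compared with $C_0$. Call $(P,P')$ light if it contains a pair of points of $E$ that is not $(\sigma,C_1a)$-heavy. By \eqref{triv} and Lemma \ref{heavy}, the other pairs of squares contribute at most $Ca^c$.

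Fix $P$ and $\theta$, and consider the squares $P'$ for which $(P,P')$ is light and $\theta\in J_{PP'}$ modulo $\pi$. Take a pair $(z,z')$ that is not heavy, belonging to any one of them. The $a$-neighborhoods of all these squares lie in $\ell_{zz'}(C_1a)\cap Q'_*$. Each neighborhood has measure at least $ca^s$, so there are at most $Ca^{\sigma-s}$ such squares. The same holds with $P$ and $P'$ exchanged.

By \eqref{CS} and \eqref{IP}, the main terms of \eqref{trade} over light pairs add up to at most
$$Ca^{-1/2}\,a^{\sigma-s}\,a^{-s}\big(a^{4s-1}(w/a)^{s+\gamma-1}\big)^{1/2}=Ca^{\sigma-1}(w/a)^{(s+\gamma-1)/2}.$$
Since $w/a\asymp a^{1/2}$, this is at most $Ca^{\gamma/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{overlap}]
If $\theta\in\Inj(E)$, the compact sets $\pi_\theta(E\cap\overline Q)$ and $\pi_\theta(E\cap\overline{Q'})$ are disjoint. So $X_w(\theta)=0$ for small $w$. Telescoping Lemma \ref{smooth} gives $\int_{\Inj(E)}X_w\,d\theta\le Cw^\kappa$.

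Off the diagonal, $[-2,2)^2\times[-2,2)^2$ is a disjoint union of products $Q\times Q'$ of dyadic squares of a common side $L\le1$, with $L\le\dist(Q,Q')\le10L$. For each $L$, at most $CL^{-s}$ of these products meet $E\times E$. Rescale and use $1_{[-w,w]}\le Cw\phi_{2w}$. For $L\ge2w$, each product then contributes at most $CwL^{2s-1}(w/L)^\kappa$ to the integral in the theorem. So scale $L$ contributes at most
$$CwL^{s-1}(w/L)^\kappa\le Cw^s(w/L)^\kappa.$$
The scales $L<2w$ together contribute at most $Cw^s$. Only scales $L\ge cTw$ occur, and the theorem follows.
\end{proof}

\section{Isolating the injective directions}\label{isolate}

We prove \eqref{inj}. After a similarity, $0\in E$ and $\diam E\ge1$. Let $G=\Inj(E)$ and suppose that $g=|G|>0$. We may assume that $s$ is close to $1$. Let $n$ be a large integer with $n(1-s)\le1$. It suffices to show that $g\le Cn^{-c}$. Note that $r\le r^s\le2r$ for $2^{-n}\le r\le1$. Let $\mu_0$ be the restriction of $\mu$ to $[-1,1)^2$, and put $f_{\theta,h}=\phi_h*\pi_\theta\mu_0$.

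\emph{A scale where the projections are nearly uniform.} We have
$$\sum_{k\le n}|2^{-k}\xi|^2|\widehat\phi(2^{-k}\xi)|^2\le C(1+2^{-n}|\xi|)^{-2}.$$
The function $(1+|\xi|)^{-2}$ is comparable to the Fourier transform of $(1-|u|)_+^2$. So Plancherel and Theorem \ref{overlap}, with $T=0$, give
$$\int_G\sum_{k\le n}4^{-k}\|f'_{\theta,2^{-k}}\|_2^2\,d\theta\le C2^n\int_G(\mu_0\times\mu_0)\{|\pi_\theta(z-z')|\le2^{-n}\}\,d\theta\le C.$$
Choose $h=2^{-k}$, $n/2\le k\le n$, with $\int_Gh^2\|f'_{\theta,h}\|_2^2\,d\theta\le C/n$. Put $w=n^{1/4}h$, which is small, and
$$\omega(z,\theta)=\int_{|u-\pi_\theta z|\le3w}|f'_{\theta,h}(u)|\,du.$$
By Cauchy--Schwarz and Theorem \ref{overlap} again,
\begin{equation}\label{osc}
\int_G\int\omega\,d\mu_0\,d\theta\le C(w/h)n^{-1/2}=Cn^{-1/4}.
\end{equation}

\emph{Points with nothing far away on their line.} Let $T=C_2g^{-1/\kappa}$, with $C_2$ large. Call $z$ \textbf{$(\theta,r)$-clear} if no $y\in E\cap[-1,1]^2$ satisfies both $|y-z|\ge Tr$ and $|\pi_\theta(y-z)|\le r$. Any such $y$ is the center of a ball of radius $r$ and measure at least $r^s/A$. So Theorem \ref{overlap} gives, for $r\le1/2$,
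\begin{equation}\label{clear}
\int_G\mu_0\{z\text{ is not }(\theta,r)\text{-clear}\}\,d\theta\le CT^{-\kappa}.
\end{equation}

Put $M=32/\eta$, $r=w/(MT)$ and $\zeta=C_2n^{-1/4}/g$. For $z\in E\cap B(0,1/2)$, let $G_z$ be the set of $\theta\in G$ such that:
\begin{enumerate}
\item[(i)] $\omega(z,\theta)\le\zeta$;
\item[(ii)] $z$ is $(\theta,3w)$-clear;
\item[(iii)] the points of $B(z,2w)$ that are not $(\theta,r)$-clear have $\mu$-measure less than $A^{-1}(\eta w/10)^s$.
\end{enumerate}
By \eqref{osc}, \eqref{clear} and Chebyshev's inequality, if $C_2$ is large there is $z$ with $|G_z|\ge g/2$. Fix this $z$. We may assume that $\zeta$ is less than a small constant, since otherwise $g\le Cn^{-1/4}$.

For $\theta\in G_z$, put $\lambda_\theta=f_{\theta,h}(\pi_\theta z)$ and $U_\theta(u)=\mu_0\{\pi_\theta y\le u\}$. By monotonicity, $U_\theta(u)$ lies between the values of $U_\theta*\phi_h$ at $u-h$ and $u+h$. With (i), this shows that for $u,u'$ within $2w$ of $\pi_\theta z$,
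\begin{equation}\label{affine}
|U_\theta(u)-U_\theta(u')-\lambda_\theta(u-u')|\le C(\lambda_\theta h+\zeta w).
\end{equation}
By regularity and (ii), the strip $\{|\pi_\theta(y-z)|<2w\}$ has $\mu_0$-measure between $cw$ and $CTw$. Hence $c\le\lambda_\theta\le CT$. The right side of \eqref{affine} is therefore at most $C\epsilon w$, where $\epsilon=Tn^{-1/4}+\zeta$.

\emph{Two nearby directions.} Let $\theta,\theta'\in G_z$ with $0<\alpha:=|\theta-\theta'|\le1/(5MT^2)$. We claim that $\alpha\le C\epsilon$.

The vector $e=\lambda_\theta e^{i\theta}-\lambda_{\theta'}e^{i\theta'}$ has length at least $\lambda_\theta\alpha/2$. By non-flatness, there is $z'\in E\cap B(z,w)$ at distance at least $\eta w$ from the line through $z$ orthogonal to $e$. By (iii), there are $(\theta,r)$-clear points $z_1,z_2\in E$ within $\eta w/10$ of $z$ and $z'$ respectively. Then
\begin{equation}\label{lower}
|\lambda_\theta\pi_\theta(z_2-z_1)-\lambda_{\theta'}\pi_{\theta'}(z_2-z_1)|\ge\lambda_\theta\alpha\eta w/4.
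\end{equation}

Now compare
$$D_\theta=U_\theta(\pi_\theta z_2)-U_\theta(\pi_\theta z_1)=\int\big(1_{\{\pi_\theta y\le\pi_\theta z_2\}}-1_{\{\pi_\theta y\le\pi_\theta z_1\}}\big)\,d\mu_0(y)$$
with $D_{\theta'}$. By (ii), both integrands vanish when $|y-z|\ge3Tw$. For the other $y$, they can differ only if $\pi_\theta(y-z_i)$ and $\pi_{\theta'}(y-z_i)$ lie on opposite sides of $0$ for some $i$. In that case
$$|\pi_\theta(y-z_i)|\le\alpha|y-z_i|\le5\alpha Tw\le r.$$
Since $z_i$ is clear, $|y-z_i|<Tr=w/M$. So in fact $|\pi_\theta(y-z_i)|\le\alpha w/M$. By \eqref{affine},
$$|D_\theta-D_{\theta'}|\le4\lambda_\theta\alpha w/M+C\epsilon w.$$
By \eqref{affine} once more, the left side of \eqref{lower} is within $C\epsilon w$ of $|D_\theta-D_{\theta'}|$. As $4/M=\eta/8$ and $\lambda_\theta\ge c$, the claim follows.

Cover $[0,\pi)$ by $CT^2$ intervals of length $1/(5MT^2)$. Each meets $G_z$ in a set of diameter at most $C\epsilon$. Therefore
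$$g\le CT^2\epsilon\le Cg^{-3/\kappa}n^{-1/4}.$$
This gives $g\le Cn^{-c}$ with $c=\kappa/(4\kappa+12)$, and Theorem \ref{power} is proved.

\section{The general case}

Theorem \ref{structure} does not require global regularity, and it needs only one good tangent at each point. By Fubini it gives the following.

\begin{theorem}
Let $E\subset\R^d$ be a Borel set with $\HH^s(E)<\infty$ and with positive lower $s$-density almost everywhere. Suppose that at almost every $x\in E$ there is a tangent measure whose support has no weak tangent that is a graph over an $m$-plane. Then $\HH^s(\pi_VE)=0$ for almost every $V\in G(d,m)$.
\end{theorem}

The hypothesis of Theorem \ref{main} is easy to check for nonlinear Cantor sets.

\begin{corollary}
Let $J\subset\C$ be the Julia set of a hyperbolic polynomial, with $s=\dim J\le1$. Suppose that the multiplier of some repelling periodic point has an argument that is an irrational multiple of $\pi$. Then for almost every $\theta$, the set $\pi_\theta J$ has zero $\HH^s$ measure and Assouad dimension $1$.
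\end{corollary}

\begin{proof}
The set $J$ is $s$-regular. By bounded distortion, each weak tangent contains a conformal image of $J\cap D$ for some disc $D$ centered on $J$ (see \cite{PU} for both facts). The disc contains an iterated preimage of the periodic point, and $J$ contains no critical points. In a linearizing coordinate, $J$ is locally invariant under division by the multiplier. So short chords of $J$ from the periodic point accumulate on every direction. Conformal maps preserve this property, and hence no weak tangent is a graph.
\end{proof}

We have not found the best exponent in Theorem \ref{power}. Corollary \ref{gasket} shows that it is at most $1$. Nor do these arguments settle the open half of Vitushkin's conjecture, that positive Favard length implies positive analytic capacity (see \cite{CDD}). Our proofs use lower density bounds throughout, and the sets in that conjecture need not have any.

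\end{document}
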